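\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}

\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Recurrence in dimension $d$ but not $d+1$]{Sets of multiple recurrence in dimension $d$ but not in dimension $d+1$}
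\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For every $d\in\N$ we construct a set of integers that is recurrent
  for all finite patterns in $\Z^d$, but not for $d+1$ commuting
  transformations. In particular, a set can be $k$-recurrent for every
  $k$ and still fail to be recurrent for two commuting
  transformations. We deduce a complete description of the ways in
  which recurrence can be limited by the dimension and the size of a
  pattern. As an application, we find a set of differences that is
  admissible in Szemer\'edi's theorem but not in the corners theorem.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Shortly after Furstenberg's ergodic proof of Szemer\'edi's theorem
\cite{Fu1}, Furstenberg and Katznelson \cite{FK1} obtained its
multidimensional version from the following result:

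\begin{theorem}[{\bf Furstenberg and Katznelson}]\label{T:FK}
  If $T_1,\ldots,T_k$ are commuting measure preserving transformations
  of a probability space $(X,\mathcal X,\mu)$ and $\mu(A)>0$, then
  $$
  \liminf_{N\to\infty}\frac1N\sum_{n=1}^N
  \mu(A\cap T_1^{-n}A\cap\cdots\cap T_k^{-n}A)>0.
  $$
\end{theorem}

We are interested in the sets to which the return time $n$ can be
restricted.

\begin{definition}
  A \emph{pattern} is a finite nonempty subset $P$ of some $\Z^d$, and
  $\dim P$ is the dimension of its affine span. Given a probability
  preserving action $(T_x)_{x\in\Z^d}$ and a measurable set $A$, put
  $$
  A_{P,n}=\bigcap_{v\in P}T_{nv}^{-1}A.
  $$
  We call $S\subset\N$ a set of \emph{$P$-recurrence} if, for every
  such action, $\mu(A)>0$ implies $\mu(A_{P,n})>0$ for some $n\in S$.
\end{definition}

The pattern $\{0,1,\ldots,k\}$ gives the usual notion of
\emph{$k$-recurrence}. The corner $C_k=\{0,e_1,\ldots,e_k\}\subset\Z^k$
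gives \emph{$k$-recurrence for commuting transformations}. (Passing to
natural extensions, one may take the transformations to be invertible.)

Furstenberg \cite{Fu2} separated $1$-recurrence from $2$-recurrence.
Frantzikinakis, Lesigne and Wierdl \cite{FLW} then proved that, for
$k\geq2$ and $\alpha$ irrational,
$$
S_k=\big\{n\in\N\colon \{n^k\alpha\}\in[1/4,3/4]\big\}
$$
is $(k-1)$-recurrent for commuting transformations and is not
$k$-recurrent. We fix $\alpha$ throughout. Later work compared the
recurrence properties of a set with those of its powers
\cite{FLW2,Gr}, and Alweiss \cite{A} (see also \cite{Gn}) found a set
that meets every nil-Bohr neighborhood of zero without being
$2$-recurrent. In all these examples a single transformation witnesses
the failure of recurrence. They leave open the following problem, which
goes back to Bergelson \cite{B} and is included in Frantzikinakis's
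list \cite{Fr}:

\begin{question}
  Is there a set that is $2$-recurrent for powers of one
  transformation, but not for commuting transformations?
\end{question}

We show that there is, even if recurrence of all orders is required for
one transformation, and that the same happens in every dimension:

\begin{bigthm}\label{T:A}
  For every $d\in\N$ there is a set $R_d\subset\N$ such that, for
  every pattern $P$:
  \begin{enumerate}
  \item[(i)] $R_d$ is a set of $P$-recurrence if and only if
    $\dim P\leq d$.
  \item[(ii)] For each $k\geq2$, $R_d\cap S_k$ is a set of
    $P$-recurrence if and only if $\dim P\leq d$ and $|P|\leq k$.
  \end{enumerate}
\end{bigthm}

The separation in \cite{FLW} corresponds to $d=k-1$ in (ii). Having all
pairs $(d,k)$ available lets us describe how the two parameters can
interact. Let $\mathcal T=\{(d,k)\colon 1\leq d<k\}$, ordered
coordinatewise. The \emph{profile} of $S$ is the set of
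$(d,k)\in\mathcal T$ such that $S$ is a set of $P$-recurrence whenever
$\dim P\leq d$ and $|P|\leq k$. A profile is obviously downward closed,
and this turns out to be the only restriction:

\begin{bigthm}\label{T:B}
  Every downward closed $\mathcal D\subset\mathcal T$ is a profile.
  In fact, there is a set that, for $|P|\geq2$, is a set of
  $P$-recurrence exactly when $(\dim P,|P|)\in\mathcal D$.
\end{bigthm}

One may wonder whether the notion of $P$-recurrence depends only on
$\dim P$ and $|P|$. It does not:

\begin{bigthm}\label{T:C}
  Let $P_K=\{0,e_1,2e_1,\ldots,Ke_1,e_2\}$. There are a
  two-dimensional pattern $Q\subset\Z^2$ and a set that is a set of
  $P_K$-recurrence for every $K$, but not a set of $Q$-recurrence.
\end{bigthm}

Our sets are defined by digit expansions. All digits but one are taken
from a set related to the zeros of a linear recurrence in
characteristic $p$, and the remaining digit is exceptional. In
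Section~\ref{S:bad} we show that a suitable pattern detects the
exceptional digit. The use of a sum of local functions to detect one
exceptional coordinate comes from Alweiss's example \cite{A}, and a
similar mechanism underlies Yekhanin's codes \cite{Y}. The identities in
characteristic $p$ are of the kind found by Lech \cite{Le} and used by
Ledrappier \cite{Ld}.

Most of the work is in Section~\ref{S:good}, where we prove that the
other patterns cannot detect the exceptional digit. Random restrictions
and the Cauchy--Schwarz inequality reduce this to a problem in
commutative algebra. The reduction is inspired by the work of Bhangale,
Khot, Liu and Minzer on abelian embeddings \cite{BKM,BKLM}, in
particular by the path trick and the idea of saturation, although we do
not use their inverse theorems. Section~\ref{S:comb} contains a
combinatorial form of Theorem~\ref{T:A}.

We write $\N_0=\N\cup\{0\}$, and we count $1$ among the powers of a
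prime.

\section{Bad sets for $P$-recurrence}\label{S:bad}

We begin with some standard facts. Part (iii) is the argument of
\cite{FLW}.

\begin{lemma}\label{L:basic}
  {\rm(i)} A set of $P$-recurrence is also a set of recurrence for the
  subsets and translates of $P$. If $\psi\colon\Z^d\to\Z^e$ is a
  homomorphism, then $P$-recurrence implies $\psi(P)$-recurrence, and
  the converse holds when $\psi$ is injective.

  {\rm(ii)} If $S\cup S'$ is a set of $P$-recurrence, then so is $S$
  or $S'$.

  {\rm(iii)} If $|P|>k$, then $S_k$ is not a set of $P$-recurrence.
\end{lemma}

\begin{proof}
  In (i) only the converse needs comment. It holds because every
  action of a subgroup of $\Z^e$ is a factor of the restriction of a
  $\Z^e$-action, namely the coinduced one. For (ii), take the product
  of two counterexamples.

  In (iii) we may assume by (i) that $P\subset\Z$ and $|P|=k+1$. Choose
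  integers $l_v$ with $\sum_v l_vv^j=0$ for $0\leq j<k$ and
  $\sum_v l_vv^k=m\neq0$. The sequences
  $$
  u(x)=x^k\alpha/m+\sum_{0\leq j<k}u_j\binom xj \pmod 1,
  \qquad (u_j)\in\mathbb T^k,
  $$
  form a torus on which the shift preserves Haar measure, and
  $\sum_v l_vu(nv)=n^k\alpha$. If $A$ is the set where $u(0)$ is at
  distance less than $1/(4\sum|l_v|)$ from $0$, then $A_{P,n}$ is empty
  for $n\in S_k$.
\end{proof}

\begin{definition}
  Let $p$ be a prime. A \emph{digit set} is a set $D\subset\N_0$ with
  $0,1\in D$ and $pD\subset D$. If $m$ is a power of $p$ we put
  $D_m=D+m\N_0$. We say that $D$ is \emph{bad} for a pattern
  $Q\subset\Z^e$ if there are a homomorphism $\chi$ from $\Z^e$ to the
  multiplicative group $1+t\F_p[[t]]$, injective on $Q$, and
  $a_v\in\F_p$, not all zero, such that
  $$
  u_n(t)=\sum_{v\in Q}a_v\chi(v)^n
  $$
  vanishes for every $n\in D$.
\end{definition}

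We will use two digit sets. For a prime $p>d+1$, let $D^{(d)}$ consist
of the sums of at most $d$ powers of $p$, with repetitions and the empty
sum allowed. For $p=5$, let
$D'=\{0\}\cup\{p^j,2p^j,3p^j\colon j\geq0\}$.

\begin{lemma}\label{L:badsets}
  The set $D^{(d)}$ is bad for $C_{d+1}$, and $D'$ is bad for some
  $Q\subset\Z^2$.
\end{lemma}

\begin{proof}
  For the first claim take $\chi(x)=\prod_{i=1}^{d+1}(1+it)^{x_i}$ and
  $$
  u_n=\sum_{i=0}^{d+1}(-1)^i\binom{d+1}{i}(1+it)^n.
  $$
  If $n=q_1+\cdots+q_s$, where $s\leq d$ and the $q_j$ are powers of
  $p$, then $(1+it)^n=\prod_j(1+it^{q_j})$. This is a polynomial in $i$
  of degree at most $d$, so $u_n=0$.

  For the second claim take $\chi(x)=(1+t)^{x_1}(1+2t)^{x_2}$. For each
  $n\in\{1,2,3\}$ there is a nonzero polynomial in two variables over
  $\F_p$ that vanishes at $((1+t)^n,(1+2t)^n)$. Let $Q$ and $(a_v)$ be
  the support and the coefficients of the product of these three
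  polynomials. Then $u_1=u_2=u_3=0$. Since $u_{pn}(t)=u_n(t^p)$ and
  $u_0=u_1(0)$, the claim follows.
\end{proof}

Now let $D$ be bad for $Q\subset\Z^e$. After a translation we may assume
that $0\in Q$. The $\chi(v)$ are distinct, so by the Vandermonde
determinant there is $b\in\N$ with $u_b\neq0$. Let $\gamma t^r$ be the
lowest term of $u_b$. We have $r\geq1$, because $\sum a_v=u_0=0$. Fix a
power $m_0>r$ of $p$. For a power $M$ of $p$, let $\phi_M(x)$ be the
coefficient of $t^{rM}$ in $\chi(x)$. Then $\phi_M(0)=0$, and for all
$x\in\Z^e$,
\begin{equation}\label{E:local}
  \sum_{v\in Q}a_v\phi_M(x+nv)=
  \begin{cases}
    0&\text{if } n\in D_{m_0M},\\
    \gamma&\text{if } n=bM.
  \end{cases}
\end{equation}
Indeed, the left side is the coefficient of $t^{rM}$ in $\chi(x)u_n$,
and we have $\chi(v)^{m_0M}\equiv1\pmod{t^{m_0M}}$ and
$u_{bM}(t)=u_b(t^M)$.

\begin{example}
  For $d=1$ and $p=3$ we have $D=\{0,1,3,9,\ldots\}$ and
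  $u_n=1+(1+t)^n+(1-t)^n$, so $u_2=2t^2$. Thus $\phi_M(x,y)$ is the
  coefficient of $t^{2M}$ in $(1+t)^x(1-t)^y$. The sum
  $$
  \phi_M(x,y)+\phi_M(x+n,y)+\phi_M(x,y+n)
  $$
  is zero in $\F_3$ if $n$ is congruent modulo $3M$ to $0$ or to a
  power of $3$, and it equals $2$ if $n=2M$.
\end{example}

We apply \eqref{E:local} to each digit of an expansion. Suppose that
every position $l\in\N$ is declared \emph{free} or \emph{marked}, and is
given a finite set $E_l\subset\N_0$ containing $0$. A marked position is
also given a power $M_l$ of $p$, and there we require
$E_l\subset D_{m_0M_l}$. Let $h_l$ be the largest value of
$\norm{nv}_\infty$, where $v\in Q$, and $n\in E_l$ or, at a marked
position, $n=bM_l$. Choose odd integers $K_l\geq3$ with
$K_l>2^{l+1}h_l$, and put $g_l=K_1\cdots K_{l-1}$.

\begin{proposition}\label{P:bad}
  Let $S$ be the set of finite sums $\sum_l n_lg_l$ in which
  $n_l=bM_l$ at one marked position and $n_l\in E_l$ at all other
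  positions. Then some subset of $\Z^e$ of positive upper density
  contains no set $x+nQ$ with $n\in S$. Hence $S$ is not a set of
  $Q$-recurrence.
\end{proposition}

\begin{proof}
  Each $x\in\Z^e$ has a unique finite expansion $x=\sum_l g_lx_l$ with
  $x_l\in\Z^e$ and $\norm{x_l}_\infty<K_l/2$. Let $\Lambda$ be the set
  of $x$ with $\norm{x_l}_\infty<K_l/2-h_l$ for all $l$. Its density in
  each box $(-g_l/2,g_l/2)^e$ is at least
  $\prod_{i\geq1}(1-2^{-i})^e>0$. Define
  $$
  F(x)=\sum_{l\text{ marked}}\phi_{M_l}(x_l)\in\F_p.
  $$
  If $x\in\Lambda$, $n\in S$ and $v\in Q$, then the digits of $x+nv$
  are $x_l+n_lv$. So \eqref{E:local} gives
  $\sum_v a_vF(x+nv)=\gamma\neq0$. As $\sum a_v=0$, the function $F$ is
  not constant on $x+nQ$. Some level set of $F$ in $\Lambda$ has
  positive upper density, and since $0\in Q$ it has the required
  property. The last assertion follows from Furstenberg's
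  correspondence principle \cite{Fu2}.
\end{proof}

\section{Good sets for $P$-recurrence}\label{S:good}

\begin{definition}
  A digit set $D$ is \emph{good} for $P\subset\Z^d$ if the following
  holds for every field $\kappa$, homomorphism
  $\chi\colon\Z^d\to\kappa^*$ and subset $P'\subset P$: if no
  $\chi(v-v')$ with $v\neq v'$ in $P'$ is a root of unity, then the
  functions $n\mapsto\chi(v)^n$, $v\in P'$, are linearly independent
  on $D$.
\end{definition}

It is enough to consider algebraically closed fields. Goodness passes to
subsets and translates of $P$. It also persists when $\Z^d$ is replaced
by a subgroup containing $P$, because a homomorphism from a subgroup to
a divisible group can be extended.

\begin{lemma}\label{L:goodsets}
  The set $D^{(d)}$ is good for every $P\subset\Z^d$, and $D'$ is good
  for every $P_K$.
\end{lemma}

\begin{proof}
  Regard $\chi$ as a point of the $d$-dimensional algebraic torus
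  $\operatorname{Hom}(\Z^d,\kappa^*)$, and the $v\in P'$ as characters
  of this torus. Let $Y$ be an irreducible component of the Zariski
  closure of $\{\chi^{p^j}\colon j\geq0\}$ that contains $\chi^{p^j}$
  for infinitely many $j$. For $v\neq v'$ in $P'$, the character $v-v'$
  is not constant on $Y$. So the characters in $P'$ are distinct on the
  group $H$ generated by $YY^{-1}$.

  Put $Y_0=\{1\}$ and $Y_{s+1}=\overline{YY_s}$. These varieties are
  irreducible, and $\dim Y_{s+1}=\dim Y_s$ for some $s\leq d$. Then
  $yY_s=Y_{s+1}$ for all $y\in Y$, so $Y_s$ is a union of cosets of
  $H$. A linear combination of the characters in $P'$ that vanishes at
  $\chi^n$ for all $n\in D^{(d)}$ vanishes on $Y_s$, hence on a coset
  of $H$. It is trivial by the linear independence of characters.

  For $D'$, put $u=\chi(e_1)$ and $w=\chi(e_2)$. A dependence has the
  form $g(u^n)=0$ or $g(u^n)=w^n$ for all $n\in D'$, where $g$ is a
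  nonzero polynomial whose exponents $i$ satisfy $ie_1\in P'$, and
  $e_2\in P'$ in the second case. If $g$ has one term, we are in the
  second case and $n=0,1$ give $w=u^i$, which is excluded. So $g$ has
  at least two terms, and then $u$ is not a root of unity. This rules
  out the first case.

  In the second case we get $g(X^s)=g(X)^s$ for $s=2,3$, since both
  sides agree at all the points $u^{p^j}$. Take $s$ different from the
  characteristic, and let $i<i'$ be the two lowest exponents of $g$.
  The monomial $X^{(s-1)i+i'}$ occurs in $g(X)^s$ but not in $g(X^s)$,
  a contradiction.
\end{proof}

The theorems will follow from the next result, which says that for a
good digit set one exceptional digit does not prevent recurrence. It is
essential that $M$ does not depend on $m$.

\begin{proposition}\label{P:good}
  Let $D$ be good for $P\subset\Z^d$. There is a power $M$ of $p$ with
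  the following property. For every power $m$ of $p$, $b\in\N$ and
  $\delta>0$, there are $N\in\N$, $\eta>0$ and a finite set
  $E\subset D_m$ containing $0$ such that, for all integers
  $g_1,\ldots,g_N$, every $\Z^d$-action and every $A$ with
  $\mu(A)\geq\delta$, we have
  $$
  \mu(A_{P,n})\geq\eta\quad\text{for some }n=n_1g_1+\cdots+n_Ng_N,
  $$
  where one $n_l$ equals $bM$ and the others belong to $E$.
\end{proposition}

\subsection{An algebraic lemma}
Let $\cR$ be the group ring of $\Z^d$ over $\Z$, with monomials $t^x$.
For an $\cR$-algebra $\cA$ put
$$
\cB_{\cA}(P)=\cA[z]\Big/\Big(\prod_{v\in P}(z-t^v)\Big).
$$
For $E\subset\N_0$, let $\langle E\rangle$ be the $\cA$-span of
$\{z^n\colon n\in E\}$ in this ring.

\begin{lemma}\label{L:algebra}
  Let $D$ be good for $P$. There is a power $M$ of $p$ such that
  $\langle M\N_0\rangle\subset\langle D_m\rangle$ in $\cB_{\cR}(P)$ for
  every power $m$ of $p$.
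\end{lemma}

\begin{proof}
  The letter $q$ will always denote a power of $p$.

  \emph{Step 1. Let $\cO$ be the localization of $\cR$ at the kernel of
  the map $\cR\to\F_p$, $t^x\mapsto1$. Then
  $\langle q\N_0\rangle\subset\langle D\rangle$ in $\cB_{\cO}(P)$ for
  some $q$.}

  Suppose not. The images of the $\langle q\N_0\rangle$ in the finitely
  generated module $W=\cB_{\cO}(P)/\langle D\rangle$ form a decreasing
  sequence of nonzero submodules. Their supports are closed, so they
  stabilize. Let $\mathfrak p$ be a minimal prime of the final support.
  After localizing at $\mathfrak p$ the submodules eventually have
  finite length, so they stabilize at a nonzero submodule of
  $W_{\mathfrak p}$. By Krull's intersection theorem, this submodule is
  not contained in $\mathfrak p^sW_{\mathfrak p}$ for some $s$. Thus
  the inclusion fails for every $q$ over the Artinian local ring
  $\cA=\cO_{\mathfrak p}/\mathfrak p^s\cO_{\mathfrak p}$. We show that
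  this is impossible.

  Let $\kappa$ be the residue field of $\cA$, whose characteristic is
  $0$ or $p$, and let $\chi(x)\in\kappa^*$ be the image of $t^x$. If
  $\chi(x)$ had order $h>1$ prime to $p$, then
  $1+t^x+\cdots+t^{(h-1)x}$ would lie in $\mathfrak p$, although it is
  a unit of $\cO$. So $\chi^q$ has torsion-free image for large $q$.

  Suppose that the characteristic is $p$. Choose representatives
  $v_i\in P$ for the distinct values of $\chi$ on $P$. The ring
  $\cB_{\cA}(P)$ splits accordingly as a product, with idempotents
  $\epsilon_i$, and $t^{-v_i}z-1$ is nilpotent in the $i$-th factor. As
  $p$ is also nilpotent, for large $q$ we have
  $$
  z^{qn}=\sum_i t^{qnv_i}\epsilon_i\qquad(n\in\N_0).
  $$
  By goodness, applied to $\chi^q$, the matrix
  $(t^{qnv_i})_{i,\,n\in D}$ has a maximal minor that is a unit. So all
  the $\epsilon_i$, and hence all the $z^{qn}$, belong to
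  $\langle qD\rangle\subset\langle D\rangle$.

  Suppose that the characteristic is $0$. By Cohen's structure theorem,
  $\cA$ is a finite dimensional algebra over a copy of its residue
  field $\kappa$. Let $\lambda$ be a $\kappa$-linear functional on
  $\cB_{\cA}(P)$ that vanishes on $\langle D\rangle$. The sequence
  $n\mapsto\lambda(z^{qn})$ satisfies a linear recurrence with
  characteristic roots $\chi(v)^q$, and for large $q$ no quotient of
  two distinct roots is a root of unity. By the Skolem--Mahler--Lech
  theorem \cite{Le}, such a sequence either is identically zero or has
  finitely many zeros. Ours vanishes on $D$, so it is zero. Thus
  $\langle q\N_0\rangle\subset\langle D\rangle$ in this case too.

  \emph{Step 2. There is a power $q_0$ of $p$ such that, for every
  field $\kappa$, homomorphism $\chi\colon\Z^d\to\kappa^*$ and
  $P'\subset P$, if the functions $\chi(v)^n$, $v\in P'$, are dependent
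  on $D$, then some $\chi(v-v')$ with $v\neq v'$ in $P'$ has order at
  most $q_0$.}

  Let $I\subset\cR$ be generated by the maximal minors of
  $(t^{nv})_{v\in P',\,n\in D}$. By goodness, each of the finitely many
  minimal primes over $I$ contains an element $t^{h(v-v')}-1$ with
  $h\geq1$ and $v\neq v'$ in $P'$. In case of dependence, the kernel of
  $\cR\to\kappa$ contains one of these primes. It suffices to take
  $q_0$ larger than all these $h$, for all $P'$.

  \emph{Step 3.} Apply Step 1 to each pattern $P'-v_0$, where
  $v_0\in P'\subset P$, inside the lattice that it generates. Let $M$
  be a power of $p$ divisible by all the resulting $q$ and by
  $q_0^{|P|}$. By Krull's theorem it suffices to prove the lemma over
  the rings $\cA=\cR/\mathfrak m^s$, where $\mathfrak m$ is a maximal
  ideal. Define $\kappa$ and $\chi$ as in Step 1.

  Partition $P$ into classes $P'$ according to the value of
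  $\chi(v)^m$. Then $\cB_{\cA}(P)=\prod_{P'}\cB_{\cA}(P')$. The
  corresponding idempotents lie in $\cA[z^m]$, because the polynomials
  $\prod_{v\in P'}(Z-t^{mv})$ are pairwise comaximal. Since
  $\langle D_m\rangle$ is an $\cA[z^m]$-module, we can treat each class
  separately. Fix a class $P'$ and $v_0\in P'$.

  If $\kappa$ has characteristic $p$, then $\chi=1$ on the lattice
  generated by $P'-v_0$. So $\cA$ is an algebra over the corresponding
  ring $\cO$. Step 1, with $t^{-v_0}z$ in place of $z$, gives the
  result.

  Otherwise, choose $q=q_0^i$ with $i<|P|$ such that $\chi^q$ and
  $\chi^{qq_0}$ take equally many values on $P'$. The quotient of two
  distinct values $\zeta$ of $\chi^q$ on $P'$ has order a power of $p$
  that does not divide $q_0$. By Step 2, the functions $\zeta^n$ are
  independent on $D$. Put
  $\cB'=\cA[Z]/(\prod_{v\in P'}(Z-t^{qv}))$. Let $\mathfrak n$ be the
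  ideal of the subring $\cA[Z^m]$ generated by $\mathfrak m$ and
  $Z^m-t^{qmv_0}$; it is nilpotent. The polynomial
  $Z^m-\chi(v_0)^{qm}$ is separable, so
  $$
  \cB'/\mathfrak n\cB'=\kappa[Z]\Big/\Big(\prod_\zeta(Z-\zeta)\Big).
  $$
  This space is spanned by the $Z^n$ with $n\in D$. By Nakayama's
  lemma, the same elements generate $\cB'$ over $\cA[Z^m]$.
  Substituting $Z=z^q$, we get
  $\langle q\N_0\rangle\subset\langle qD_m\rangle\subset\langle
  D_m\rangle$ in $\cB_{\cA}(P')$, as required.
\end{proof}

\subsection{Columns that cannot be detected}
We now work in an abstract setting. A \emph{column} is a $k$-tuple
$\sigma=(\sigma_1,\ldots,\sigma_k)$ of symbols, called \emph{letters}.
We write $\sigma[j\colon a]$ for the column obtained by putting $a$ in
row $j$, and $\sigma_{-j}$ for the one obtained by deleting row $j$. For
a set $\Sigma$ of columns, $\Sigma_{-j}=\{\sigma_{-j}\colon
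\sigma\in\Sigma\}$.

A \emph{word} $w$ is a sequence of $N$ columns. Its rows are denoted by
$w_1,\ldots,w_k$, and $w^{i\to\tau}$ is the word in which the $i$-th
column has been replaced by $\tau$. A \emph{test} is a function
$f(w)=f_1(w_1)\cdots f_k(w_k)$, where the $f_j$ take values in
$[-1,1]$. For a finitely supported probability measure $\nu$ on columns,
put
$$
L^\nu(f)=\E_{w\sim\nu^N}f(w),\qquad
L_i^\nu(f,\tau)=\E_{w\sim\nu^N}f(w^{i\to\tau}),
$$
$$
\Delta_N(\nu,\tau)=\sup_{f}\frac1N\sum_{i=1}^N
\big|L_i^\nu(f,\tau)-L^\nu(f)\big|,
$$
where the supremum is over all tests.

\begin{definition}
  We write $\Sigma\vdash\tau$ if $\Delta_N(\nu,\tau)\to0$ as
  $N\to\infty$ for some finitely supported probability measure $\nu$ on
  $\Sigma$.
\end{definition}

Let $\lambda$ be a probability measure with $\nu\geq\rho\lambda$. The
function $d\lambda/d\nu-1$, evaluated at the $N$ columns, gives $N$
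orthogonal functions of squared norm at most $1/\rho$. By Bessel's
inequality,
\begin{equation}\label{E:Bessel}
  \sum_{i=1}^N\big|\E_{\sigma\sim\lambda}L_i^\nu(f,\sigma)-L^\nu(f)\big|^2
  \leq1/\rho.
\end{equation}
In particular $\Delta_N(\nu,\sigma)\leq(N\nu(\sigma))^{-1/2}$, so
$\Sigma\vdash\sigma$ for all $\sigma\in\Sigma$.

\begin{lemma}\label{L:measure}
  Suppose that $\Delta_N(\lambda,\tau)\to0$.

  {\rm(i)} For every $\varepsilon>0$ there is $r$ such that
  $\Delta_N(\nu,\tau)\leq\varepsilon$ whenever $\nu\geq(r/N)\lambda$.

  {\rm(ii)} Fix $r$ and put
  $\lambda_N=(1-r/N)\lambda+(r/N)\delta_\tau$. Then
  $L^{\lambda_N}(f)-L^\lambda(f)\to0$, uniformly over tests $f$ on
  words of length $N$, $N-1$ or $N-2$.
\end{lemma}

\begin{proof}
  (i) Write $\nu=\rho\lambda+(1-\rho)\nu'$ with $\rho=r/N$. Sample $w$
  by putting each position in a set $I$ independently with probability
  $\rho$, and then using $\lambda$ on $I$ and $\nu'$ elsewhere. We have
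  $$
  L_i^\nu(f,\tau)-\E_{\sigma\sim\lambda}L_i^\nu(f,\sigma)
  =\rho^{-1}\E\big[{\bf 1}_{i\in I}\big(f(w^{i\to\tau})-f(w)\big)\big].
  $$
  Given $I$ and the columns outside $I$, the function $f$ is a test on
  the remaining columns. Together with \eqref{E:Bessel}, this gives
  $$
  \Delta_N(\nu,\tau)\leq r^{-1/2}
  +r^{-1}\E\big[|I|\,\Delta_{|I|}(\lambda,\tau)\big].
  $$
  Now use $\E|I|=r$ and
  $s\Delta_s(\lambda,\tau)\leq\varepsilon s/2+O_\varepsilon(1)$.

  (ii) Let $\nu=(1-s)\lambda+s\delta_\tau$ with $0\leq s\leq1/2$. The
  derivative of $L^\nu(f)$ with respect to $s$ is
  $(1-s)^{-1}\sum_i(L_i^\nu(f,\tau)-L^\nu(f))$, which is uniformly
  $o(N)$ by (i). Integrate over $[0,r/N]$.
\end{proof}

The next lemma gives two ways of enlarging $\Sigma$ at no cost.

\begin{lemma}\label{L:enlarge}
  Suppose that $\Sigma\cup\{\tau\}\vdash\tau'$, and that every letter
  of $\tau'$ occurs in the corresponding row of $\Sigma$. Then
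  $\Sigma\vdash\tau'$ in each of the following cases:

  {\rm(i)} $\Sigma\vdash\tau$.

  {\rm(ii)} For some $j$ we have $\Sigma_{-j}\vdash\tau_{-j}$, and
  $\tau_j$ does not occur in row $j$ of $\Sigma$.
\end{lemma}

\begin{proof}
  We may assume that $\Sigma$ is finite. Let $\nu$ be uniform on
  $\Sigma$, and let $\varepsilon>0$. By Lemma~\ref{L:measure}(i) there
  is $r$ such that $\nu_N=(1-r/N)\nu+(r/N)\delta_\tau$ satisfies
  $\Delta_N(\nu_N,\tau')\leq\varepsilon$ for large $N$. In case (i),
  Lemma~\ref{L:measure} gives
  $\Delta_N(\nu,\tau')\leq\varepsilon+o(1)$, and we are done.

  In case (ii), say $j=1$. Put $a=\tau'_1$ and choose $\sigma\in\Sigma$
  with $\sigma_1=a$. Given a test $f$, let $g=f_2\cdots f_k$, let $s_i$
  be the sign of $L_i^\nu(f,\tau')-L_i^\nu(f,\sigma)$, and put
  $$
  G(w)=\frac1N\sum_i s_i{\bf 1}_{w_{1,i}=a}
  \big(g(w^{i\to\tau'})-g(w^{i\to\sigma})\big).
  $$
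  For $\lambda\in\{\nu,\nu_N\}$ let
  $\Phi^\lambda=\E_{\lambda^N}(G\mid w_1)$; its norms are taken with
  respect to $\lambda^N$. For every function $h$ of the first row,
  \begin{equation}\label{E:dual}
    \E_{\lambda^N}(h\Phi^\lambda)=\frac{\lambda_a}{N}\sum_i s_i
    \big(L_i^\lambda(hg,\tau')-L_i^\lambda(hg,\sigma)\big),
  \end{equation}
  where $\lambda_a$ is the probability that the first letter is $a$.
  Taking $h=\operatorname{sign}\Phi^{\nu_N}$ and using $|G|\leq2$, we
  get $\norm{\Phi^{\nu_N}}_2^2\leq2\varepsilon+o(1)$.

  Let $\lambda^{(2)}$ be the law of two samples from $\lambda$ that
  share their first letter and are conditionally independent given it.
  Then $\norm{\Phi^\lambda}_2^2=\E\,G(w)G(w')$, where the pairs of
  columns of $w,w'$ are independent with law $\lambda^{(2)}$. Since
  $\tau_1$ is a new letter,
  $$
  \nu_N^{(2)}=(1-r/N)\nu^{(2)}+(r/N)\delta_{(\tau,\tau)}.
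  $$
  After deleting the first row, regard a pair of columns as one column
  with $k-1$ rows whose letters are pairs. The support of $\nu^{(2)}$
  contains a diagonal copy of $\Sigma_{-1}$, so Lemma~\ref{L:measure}
  applies to $\nu^{(2)}$ and the diagonal copy of $\tau_{-1}$.

  Expand $G(w)G(w')$ as an average over two positions $i,i'$, and
  condition on the pairs at these positions. Their laws under the two
  measures differ by $O(r/N)$. What remains is a signed sum of four
  tests with $k-1$ rows. Hence, uniformly in $f$,
  $$
  \norm{\Phi^\nu}_2^2=\norm{\Phi^{\nu_N}}_2^2+o(1)
  \leq2\varepsilon+o(1).
  $$
  Now \eqref{E:dual} with $\lambda=\nu$ and $h=f_1$ gives
  $\Delta_N(\nu,\tau')\leq|\Sigma|\sqrt{2\varepsilon}+o(1)$.
\end{proof}

We need two kinds of configurations of columns. A \emph{cube} is a
family $(\sigma^\omega)_{\omega\in\{0,1\}^k}$ such that
$\sigma^\omega_j$ does not depend on $\omega_j$, for each $j$.

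A \emph{chain} consists of columns $\sigma^1,\ldots,\sigma^{2n}$ and
rows $j_0,\ldots,j_{2n}$ such that $j_s=1$ exactly when $s$ is even, and
$\sigma^s,\sigma^{s+1}$ agree in row $j_s$ for $1\leq s<2n$. It goes
from the letter $\sigma^1_1$ to the letter $\sigma^{2n}_1$. Chains can
be reversed and concatenated. A \emph{companion} of this chain is a
chain $(\tilde\sigma^s)$ with the same rows $j_s$, such that
$\tilde\sigma^s$ agrees with $\sigma^s$ outside the rows $j_{s-1}$ and
$j_s$.

Two letters $a,a'$ are \emph{interchangeable} in row $j$ if
$\Sigma\vdash\sigma[j\colon a']$ for all $\sigma\in\Sigma$ with
$\sigma_j=a$, and likewise with $a$ and $a'$ exchanged.

\begin{lemma}\label{L:rules}
  {\rm(i)} If two columns of $\Sigma$ differ only in row $j$, their
  letters in that row are interchangeable.

  {\rm(ii)} Suppose that all columns of a cube belong to $\Sigma$,
  except possibly the column $\tau$ at one vertex, and that
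  $\tau[1\colon a]\in\Sigma$. Then $a$ and $\tau_1$ are interchangeable
  in row $1$.

  {\rm(iii)} Suppose that two chains in $\Sigma$ have the same rows
  $j_s$, the same initial letter and the same last column. Suppose that
  they have companions in $\Sigma$ that start at $a$ and $a'$
  respectively and have the same last column. Then $a$ and $a'$ are
  interchangeable in row $1$.
\end{lemma}

\begin{proof}
  We may assume that $\Sigma$ is finite, and that $j=1$ in (i). Call a
  \emph{frame} a finite probability space $\Theta$ without null points,
  together with maps $\pi_0,\ldots,\pi_s$ from $\Theta$ to letters. We
  call these maps \emph{views}, and $\pi_0$ the \emph{main view}. For a
  real function $g$ of $N$ letters put
  $$
  \norm g_\Theta=\sup_{|f_j|\leq1}\Big|\E_{\theta\in\Theta^N}\,
  g(\pi_0\theta)\prod_{j=1}^sf_j(\pi_j\theta)\Big|.
  $$
  Let $\nabla_ig$ be the difference of the two functions obtained by
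  setting the $i$-th variable of $g$ equal to $a$ and to $a'$. Say that
  $\Theta$ \emph{merges} $a$ and $a'$ if
  $$
  \sup_{|g|\leq1}\frac1N\sum_{i=1}^N\norm{\nabla_ig}_\Theta\to0.
  $$
  The set $\Sigma$ is a frame, with the rows as views and row $1$ as
  main view. If $\sigma_1=a$, then
  $|L_i(f,\sigma)-L_i(f,\sigma[1\colon a'])|\leq\norm{\nabla_if_1}_\Sigma$.
  So it suffices to show that this frame merges the two letters. We use
  two observations.

  (a) \emph{If two points of $\Theta$ have main views $a\neq a'$ and
  agree in all other views, then $\Theta$ merges $a$ and $a'$.} The
  measure on $\Theta$ dominates $\rho$ times the uniform measure on the
  two points, for some $\rho>0$. Sample a set $I$ as in
  Lemma~\ref{L:measure}, and let $\mathcal F$ be generated by $I$ and
  the coordinates outside $I$. All views except the main one are
  $\mathcal F$-measurable, and $\E(\nabla_ig\mid\mathcal F)$ is
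  independent of the event $i\in I$. Thus
  $$
  \sum_i\norm{\nabla_ig}_\Theta^2\leq
  \rho^{-1}\E\sum_{i\in I}\E(\nabla_ig\mid\mathcal F)^2\leq4/\rho,
  $$
  where the last step is Bessel's inequality on $\{a,a'\}^I$.

  (b) Let $J$ be a set of views not containing the main one. The
  \emph{double} $\Theta'$ of $\Theta$ over $J$ consists of the pairs of
  points that agree in the views in $J$, with the conditionally
  independent measure. Its views are the two copies of each view
  outside $J$, and its main view is the first copy of $\pi_0$. The
  Cauchy--Schwarz inequality gives
  $\norm g_\Theta^2\leq\norm g_\infty\norm g_{\Theta'}$. So \emph{if a
  double of $\Theta$ merges $a$ and $a'$, then so does $\Theta$.}

  Part (i) follows from (a). For (ii), put $\tau$ at the vertex $0$.
  Double $\Sigma$ over row $2$, then over both copies of row $3$, and
  so on up to row $k$. The points of the resulting frame are all
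  families $(\sigma^\omega)$ in $\Sigma$, indexed by
  $(\omega_2,\ldots,\omega_k)$, in which $\sigma_j^\omega$ does not
  depend on $\omega_j$ for $j\geq2$. The views are their first letters.
  Replace $\tau$ by $\tau[1\colon a]$ and apply (a) to the two faces
  $\omega_1=0$ and $\omega_1=1$ of the cube.

  For (iii), take the infinite tree in which each vertex has one edge
  of each color $1,\ldots,k$, and fix a vertex $o_1$. Let $U$ be a
  finite subtree that contains $o_1$ but not its edge of color $1$. Let
  $\Theta_U$ be the set of labelings of the vertices of $U$ by columns
  of $\Sigma$ in which the ends of each edge of color $j$ agree in row
  $j$. Each edge leaving $U$ gives a view: if its color is $j$, this is
  the $j$-th letter at its end in $U$. The edge of color $1$ at $o_1$
  gives the main view.

  For $U=\{o_1\}$ we get $\Sigma$. Doubling over one view replaces $U$
  by its union with its mirror image in the corresponding edge. By
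  repeated doubling we therefore reach a frame $\Theta_U$ in which $U$
  contains the path $o_1,\ldots,o_{2n}$ with edge colors
  $j_1,\ldots,j_{2n-1}$. Prolong this path, using the colors $1$ and
  $j_{2n-1}$ alternately, until it leaves $U$ through an edge that we
  call the exit. Prolong the two chains and their companions by
  repeating their last columns.

  Label the path by the first chain, and give every other vertex of $U$
  the label of the nearest vertex of the path. This is a point
  $\theta\in\Theta_U$. Replacing the labels on the path, and only
  those, by the companion gives a point $\tilde\theta\in\Theta_U$. It
  agrees with $\theta$ in all views except the main view and the exit.
  The second chain gives $\theta'$ and $\tilde\theta'$ in the same way.
  Double $\Theta_U$ over all views other than these two. By hypothesis,
  the points $(\tilde\theta,\theta)$ and $(\tilde\theta',\theta')$ of
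  the double have main views $a$ and $a'$ and agree in the other three
  views. So (a) and (b) finish the proof.
\end{proof}

\subsection{An abelian group of obstructions}
Let $\Sigma^\circ$ be the set of columns $\tau$ whose letters occur in
the corresponding rows of $\Sigma$, and that satisfy
$\Sigma_{-j}\vdash\tau_{-j}$ for every $j$. For such columns, the
failure of $\Sigma\vdash\tau$ is measured by an abelian group.

\begin{proposition}\label{P:group}
  Let $k\geq2$ and let $\Sigma$ be countable. Suppose that any two
  letters in the first row of $\Sigma$ are joined by a chain in
  $\Sigma$. Then there are an abelian group $V$ and a map
  $c\colon\Sigma^\circ\to V$ such that $c(\tau)=0$ if and only if
  $\Sigma\vdash\tau$, and
  \begin{equation}\label{E:cube}
    \sum_{\omega\in\{0,1\}^k}(-1)^{|\omega|}c(\sigma^\omega)=0
  \end{equation}
  for every cube in $\Sigma^\circ$, where $|\omega|=\sum_j\omega_j$.
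\end{proposition}

\begin{proof}
  \emph{Step 1: Saturation.} Add columns to $\Sigma$ one at a time, as
  in cases (i) and (ii) of Lemma~\ref{L:enlarge}, using a new letter
  whenever case (ii) is applied. Each relation $\vdash$ is witnessed by
  finitely many columns. So we can order the additions in a sequence
  whose union $\Gamma$ satisfies
  $$
  \Gamma\vdash\tau\implies\tau\in\Gamma,\qquad
  \Gamma_{-j}\vdash\tau\implies\tau\in\Gamma_{-j}\quad(1\leq j\leq k).
  $$
  By Lemma~\ref{L:enlarge}, a column $\tau\in\Sigma^\circ$ belongs to
  $\Gamma$ if and only if $\Sigma\vdash\tau$.

  Interchangeability for $\Gamma$ is an equivalence relation on the
  letters of each row, and membership in $\Gamma$ depends only on the
  classes of the letters. Replace every letter by a fixed
  representative of its class. From now on, the conclusion of
  Lemma~\ref{L:rules} for $\Gamma$ is that the two letters are equal.
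  In particular, any $k-1$ entries of a column of $\Gamma$ determine
  the remaining one. If $k=2$, every chain is therefore constant, so
  $\Sigma$ has collapsed to one column and we can take $V=0$. Assume
  that $k\geq3$.

  Let $\Gamma^\circ$ be the set of $\sigma$ with
  $\sigma_{-j}\in\Gamma_{-j}$ for all $j$. It contains the image of
  $\Sigma^\circ$. For $\sigma\in\Gamma^\circ$, let $\ell_j(\sigma)$ be
  the unique letter with $\sigma[j\colon\ell_j(\sigma)]\in\Gamma$. We
  refer to this replacement as \emph{adjusting row $j$}.

  For letters of row $j$, write $a\sim a'$ if they can replace each
  other in the columns of $\Gamma_{-l}$, for every $l\neq j$. Let
  $\bar a$ be the class of $a$. Replacing a letter by an equivalent one
  preserves $\Gamma^\circ$. Also, Lemma~\ref{L:rules}(i), applied to
  each $\Gamma_{-l}$, shows that $\ell_j(\sigma)\sim\sigma_j$.

  \emph{Step 2: Transport along chains.} Let $\Omega$ be the set of
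  letters of row $1$ that are joined to those of $\Sigma$ by chains in
  $\Gamma$. It is a union of classes. Indeed, if $\sigma\in\Gamma$ and
  $x\sim\sigma_1$, then adjusting row $3$ of $\sigma[1\colon x]$ gives
  a column of $\Gamma$ that agrees with $\sigma$ in row $2$.

  Take a chain in $\Gamma$ from $a$ to $a'$. For each $x\in\bar a$ it
  has a unique companion in $\Gamma$ that starts at $x$: put $x$ in the
  first column and adjust row $j_1$, copy the new letter to the second
  column and adjust row $1$, and so on. Sending $x$ to the final letter
  defines a map $\bar a\to\bar a'$, and the reversed chain gives its
  inverse.

  If $a=a'$, this map is the identity. To see this, suppose that it
  sends $x$ to $x'$. Consider the chain with the same rows in which
  every column equals the last column of the given chain. Its companion
  starting at $x'$ also ends at $x'$. The last columns of the two
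  companions agree outside row $j_{2n-1}$, so they are equal.
  Lemma~\ref{L:rules}(iii) gives $x=x'$.

  Hence the map depends only on $a,a'\in\Omega$. We denote it by
  $\Pi_{a,a'}$ and call it a \emph{transport}. A companion of a chain
  has the same companions as the chain itself, so
  $$
  \Pi_{a,a'}(a)=a',\qquad \Pi_{a',a''}\Pi_{a,a'}=\Pi_{a,a''},\qquad
  \Pi_{x,\Pi_{a,a'}(x)}=\Pi_{a,a'}\quad(x\in\bar a).
  $$
  It follows that transports are closed under composition, and that
  those from $\bar a$ to itself form a group $V_{\bar a}$ acting simply
  transitively on $\bar a$.

  This group is abelian. Fix $\sigma\in\Gamma$ with $\sigma_1=a$, put
  $y_0=\sigma_2$ and $z_0=\sigma_3$, and let
  $h(y,z)=\ell_1(\sigma[2\colon y][3\colon z])$ for $y\sim y_0$ and
  $z\sim z_0$. Chains of two columns show that the maps
  $$
  U_z\colon h(\cdot,z_0)\mapsto h(\cdot,z),\qquad
  U'_y\colon h(y_0,\cdot)\mapsto h(y,\cdot)
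  $$
  belong to $V_{\bar a}$. As $h$ is a bijection onto $\bar a$ in each
  variable, each of the two families exhausts $V_{\bar a}$. Both
  $U_zU'_y$ and $U'_yU_z$ send $a$ to $h(y,z)$, so they are equal.

  Consequently all transports $\bar a\to\bar a'$ induce the same
  isomorphism $V_{\bar a}\to V_{\bar a'}$. We obtain one abelian group
  $V$ that acts simply transitively on every class in $\Omega$ and
  commutes with all transports. For $a\sim a'$, write $a'-a$ for the
  element of $V$ that takes $a$ to $a'$.

  \emph{Step 3: The map $c$.} For $\sigma\in\Gamma^\circ$ with
  $\sigma_1\in\Omega$ put
  $$
  c(\sigma)=\sigma_1-\ell_1(\sigma).
  $$
  This vanishes exactly when $\sigma\in\Gamma$. If two such columns
  $\sigma,\sigma'$ agree in row $j$ and $x\sim\sigma_j$, then
  \begin{equation}\label{E:edge}
    c(\sigma[j\colon x])-c(\sigma)=c(\sigma'[j\colon x])-c(\sigma').
  \end{equation}
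  For $j=1$ both sides equal $x-\sigma_1$. For $j\neq1$, adjusting row
  $1$ in $\sigma$ and $\sigma'$ gives a chain of two columns. Its
  transport takes $\ell_1(\sigma)$ to $\ell_1(\sigma')$ and
  $\ell_1(\sigma[j\colon x])$ to $\ell_1(\sigma'[j\colon x])$. Since it
  commutes with $V$, we get \eqref{E:edge}.

  Now take a cube. The two ends of an edge in direction $j$ share their
  $j$-th letter. If we replace this letter at both ends by an
  equivalent one, we get another cube, and by \eqref{E:edge} the sum in
  \eqref{E:cube} is unchanged. Follow a Hamiltonian path in
  $\{0,1\}^k$, and on each of its edges change the shared letter so as
  to adjust the earlier column. At the end, all columns belong to
  $\Gamma$ except possibly the last one, $\tau$.
  Lemma~\ref{L:rules}(ii) gives $\tau_1=\ell_1(\tau)$, so
  $\tau\in\Gamma$ as well. This proves \eqref{E:cube}.
\end{proof}

\subsection{Proof of Proposition~\ref{P:good}}
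For a pattern $P\subset\Z^d$ we use columns with rows indexed by $P$ and
letters in $\Z^d$. Put
$$
\sigma(x,n)=(x+nv)_{v\in P},\qquad
\Sigma_{P,m}=\{\sigma(x,n)\colon x\in\Z^d,\ n\in D_m\}.
$$

\begin{lemma}\label{L:derive}
  Let $D$ be good for $P$. There is a power $M$ of $p$ such that
  $\Sigma_{P,m}\vdash\sigma(x,n)$ for every power $m$ of $p$, all
  $x\in\Z^d$ and all $n\in M\N_0$.
\end{lemma}

\begin{proof}
  We use induction on $|P|$, the case $|P|=1$ being trivial.
  Translating $P$ only reparametrizes $x$, so we may assume that
  $0\in P$, and we let $0$ index the first row. The set
  $\Sigma=\Sigma_{P,m}$ is invariant under translating all letters, so
  it suffices to treat $x=0$. We may then replace $\Z^d$ by the
  subgroup generated by $P$.

  For $v\in P\setminus\{0\}$, the columns $\sigma(x,1)$ and
  $\sigma(x+v,0)$ form a chain from $x$ to $x+v$. So
  Proposition~\ref{P:group} applies. By the induction hypothesis there
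  is a power $M_1$ of $p$, independent of $m$, such that
  $\sigma(x,n)\in\Sigma^\circ$ whenever $n\in M_1\N_0$. Define an
  additive map $C\colon\cR[z]\to V$ by
  $$
  C(t^xz^n)=c\big(\sigma(M_1x,M_1n)\big).
  $$
  It vanishes on $t^xz^n$ for $n\in D_m$, since $M_1D_m\subset D_m$.
  The columns
  $$
  \sigma\Big(M_1\Big(x-\sum_{v\in P}\omega_vv\Big),\,M_1(n+|\omega|)\Big),
  \qquad\omega\in\{0,1\}^P,
  $$
  form a cube. By \eqref{E:cube}, $C$ vanishes on
  $t^xz^n\prod_{v\in P}(1-t^{-v}z)$, so it factors through
  $\cB_{\cR}(P)$. If $M_2$ is given by Lemma~\ref{L:algebra}, then
  $C(z^n)=0$ for $n\in M_2\N_0$. Thus $M=M_1M_2$ works.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:good}]
  We may assume that $|P|\geq2$, so that the column $\sigma(x,n)$
  determines $n$. Take $M$ from Lemma~\ref{L:derive} and put
  $\tau=\sigma(0,bM)$. Choose a finitely supported $\nu$ on
  $\Sigma_{P,m}$ with $\Delta_N(\nu,\tau)\to0$. Let $E$ consist of $0$
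  and the values of $n$ that occur in the support of $\nu$.

  By the density Hales--Jewett theorem \cite{FK2}, there is $r$ such
  that every subset of $P^r$ of density at least $\delta/2$ contains a
  combinatorial line. Put $\eta=2^{-r-2}(|P|+1)^{-r}\delta$. Let
  $s_1,\ldots,s_r$ be any integers. For a set of $y\in X$ of measure at
  least $\delta/2$, the set
  $$
  \{(v_1,\ldots,v_r)\in P^r\colon T_{s_1v_1+\cdots+s_rv_r}y\in A\}
  $$
  has density at least $\delta/2$. There are at most $(|P|+1)^r$ lines.
  So some nonempty $J\subset\{1,\ldots,r\}$ satisfies
  \begin{equation}\label{E:IP}
    \mu(A_{P,s_J})\geq2^{r+1}\eta,\qquad\text{where }
    s_J=\sum_{j\in J}s_j.
  \end{equation}

  Choose $N_0$ such that $\Delta_{N'}(\nu,\tau)\leq\eta$ for all
  $N'\geq N_0$. Put $N=rN_0$ and split the positions into $r$ blocks of
  length $N_0$. Let $w=(\sigma(x_l,n_l))_{l\leq N}$ have law $\nu^N$,
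  and apply \eqref{E:IP} with $s_j$ equal to the sum of $n_lg_l$ over
  the $j$-th block. Averaging over $w$, we find a nonempty union $I$ of
  blocks such that
  $$
  \E_w\,\mu(A_{P,n(w)})\geq2\eta,\qquad\text{where }
  n(w)=\sum_{l\in I}n_lg_l.
  $$
  For each $y\in X$, the function
  $$
  f^y(w)=\prod_{v\in P}{\bf 1}_A\big(T_{\sum_{l\in I}g_lw_{v,l}}\,y\big)
  $$
  is a test on the positions in $I$, and
  $\int f^y(w)\,d\mu(y)=\mu(A_{P,n(w)})$. Therefore
  $$
  \frac1{|I|}\sum_{i\in I}\E_w\,\mu\big(A_{P,n(w^{i\to\tau})}\big)
  \geq2\eta-\Delta_{|I|}(\nu,\tau)\geq\eta.
  $$
  Every $n(w^{i\to\tau})$ has the required form, with the digit $0$ at
  the positions outside $I$.
\end{proof}

\subsection{Proofs of the theorems}
To handle the intersections with $S_k$, we use
\cite[Proposition~3.2]{FLW} in the following form. If
$T_1,\ldots,T_{k-1}$ commute and $\psi$ is a real polynomial of degree
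at least $k$ with irrational leading coefficient, then
\begin{equation}\label{E:FLW}
  \lim_{H\to\infty}\frac1H\sum_{h=1}^H
  \Big({\bf 1}_{[1/4,3/4]}(\{\psi(h)\})-\frac12\Big)\,
  \mu(A\cap T_1^{-h}A\cap\cdots\cap T_{k-1}^{-h}A)=0.
\end{equation}

\begin{corollary}\label{C:main}
  Let $D$ be bad for $Q$. There is a set $S\subset\N$ that is not a set
  of $Q$-recurrence, and such that $S\cap S_k$ is a set of
  $P$-recurrence whenever $D$ is good for $P$ and
  $k\geq\max(2,|P|)$.
\end{corollary}

\begin{proof}
  We choose the data of Proposition~\ref{P:bad} in stages, one for each
  of the countably many triples $(P,k,\delta)$ with $P,k$ as above and
  $1/\delta\in\N$. Recall that $b$ and $m_0$ were fixed in
  Section~\ref{S:bad}.

  At a given stage, take $M$ from Proposition~\ref{P:good}, and then
  take $N,\eta,E$ for $m=m_0M$. Declare the next $N$ positions marked,
  with $M_l=M$ and $E_l=E$, and choose their $K_l$. Let $F$ be the
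  finite set of sums $\sum n_lg_l$ over these positions in which one
  digit is $bM$ and the others are in $E$. Declare the following
  position $l$ free. The number $g=g_l$ is already determined.

  For $n\in F$, the set $H_n=\{h\in\N\colon n+hg\in S_k\}$ is a set of
  $P$-recurrence. This follows from Theorem~\ref{T:FK} and
  \eqref{E:FLW} with $\psi(h)=(n+hg)^k\alpha$. Moreover, a finite
  subset of $H_n$ suffices for all sets of measure at least $\eta$ in
  all actions. Otherwise, we could code the counterexamples as shift
  invariant measures on $\{0,1\}^{\Z^d}$, and a weak$^*$ limit would
  contradict the $P$-recurrence of $H_n$. Let $E_l$ be the union of
  $\{0\}$ and these finite subsets, and choose $K_l$. This ends the
  stage.

  The resulting set $S$ is not a set of $Q$-recurrence, by
  Proposition~\ref{P:bad}. If $\mu(A)\geq\delta$, the stage
  $(P,k,\delta)$ provides $n\in F$ with $\mu(A_{P,n})\geq\eta$, and
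  then $h\in E_l\cap H_n$ such that $(A_{P,n})_{P,hg}$ has positive
  measure. This set is contained in $A_{P,n+hg}$, and
  $n+hg\in S\cap S_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
  Let $R_d$ be the set given by Corollary~\ref{C:main} for $D^{(d)}$
  and $C_{d+1}$; see Lemmas~\ref{L:badsets} and \ref{L:goodsets}. By
  Lemma~\ref{L:basic}(i), patterns of dimension at most $d$ reduce to
  patterns in $\Z^d$. This gives the recurrence assertions. If
  $\dim P>d$, then $P$ contains a translate of the image of $C_{d+1}$
  under an injective homomorphism, so $R_d$ is not a set of
  $P$-recurrence. If $|P|>k$, Lemma~\ref{L:basic}(iii) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
  Put $R_\infty=S_\infty=\N$. Theorem~\ref{T:A}(ii) remains true when
  $d$ or $k$ is infinite, by Theorem~\ref{T:A}(i), Theorem~\ref{T:FK},
  \eqref{E:FLW} and Lemma~\ref{L:basic}(iii). A nonincreasing sequence
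  in $\N_0\cup\{\infty\}$ takes finitely many values. So the downward
  closure of $\mathcal D$ in $\N^2$ is a finite union of rectangles
  $\{d\leq d_i,\ k\leq k_i\}$, with $1\leq d_i\leq\infty$ and
  $2\leq k_i\leq\infty$. By Lemma~\ref{L:basic}(ii), the set
  $\bigcup_i(R_{d_i}\cap S_{k_i})$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:C}]
  Apply Corollary~\ref{C:main} to $D'$ and the pattern $Q$ of
  Lemma~\ref{L:badsets}. By Lemma~\ref{L:goodsets}, the resulting set
  is recurrent for every $P_K$. It is then recurrent for all patterns
  of dimension at most $1$, so $\dim Q=2$.
\end{proof}

\section{Combinatorial consequence}\label{S:comb}

By the correspondence principle, if $S$ is a set of $P$-recurrence, then
every subset of $\Z^d$ of positive upper density contains a set $x+nP$
with $n\in S$. Theorem~\ref{T:A} and Proposition~\ref{P:bad} therefore
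give:

\begin{corollary}
  Let $d\in\N$. For every finite $P\subset\Z^d$, every subset of $\Z^d$
  of positive upper density contains a set $x+nP$ with $n\in R_d$.
  However, some subset of $\Z^{d+1}$ of positive upper density contains
  no corner $\{x,x+ne_1,\ldots,x+ne_{d+1}\}$ with $n\in R_d$.
\end{corollary}

Thus Szemer\'edi's theorem holds for progressions of every length with
common difference in $R_1$, while the corners theorem in $\Z^2$ fails
for this set of differences.

\begin{remarks}
  The function $F$ in Proposition~\ref{P:bad} is controlled only where
  no carries occur, so we do not obtain the corresponding separation
  for finite colorings. We also do not decide the analogous question
  for sets of convergence. Finally, in view of Theorem~\ref{T:C}, one
  may ask whether $P$-recurrence implies $Q$-recurrence only when $Q$
  is contained in a rational affine image of $P$. We leave this open,
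  even for $P=\{0,1,3\}$ and $Q=\{0,1,2\}$.
\end{remarks}

\end{document}
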